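# Generic metrics theorems for PU(N) monopoles and for instantons with arbitrary structure group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unperturbed PU(N) monopole equations on a closed four-manifold are transverse at all irreducible solutions with non-zero spinor, for a generic Riemannian metric. This holds in every rank, unless N is even and the fixed abelian background connection is flat. For N = 2 it removes all the perturbations from the transversality theorems of Feehan–Leness, Feehan and Teleman. The same argument extends the Freed–Uhlenbeck theorem to instantons with full holonomy in any compact Lie group, and gives a generic metrics theorem for the Seiberg–Witten equations. All three results hold in families.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth four-manifold. *Generic* means belonging to a residual set in the $C^\infty$ topology. A solution of a gauge-theoretic equation is *regular* if the linearized equation at that solution is surjective.

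Fix a metric $g_0$, a spin$^c$ structure $(\rho_0,W=W^+\oplus W^-)$ and a unitary connection on $\det W^+$. For any other metric $g$, compose $\rho_0$ with the positive symmetric isometry $(T^*X,g)\to(T^*X,g_0)$ to get a Clifford map $\rho$. Let $E$ be a Hermitian bundle of rank $N\ge2$, with a fixed unitary connection on $\det E$. The *unperturbed PU(N) monopole equations* are

$$(F_A^+)_0=\rho^{-1}(\Phi\otimes\Phi^*)_{00},\qquad D_A\Phi=0. \tag{1}$$

Here $A$ is a unitary connection on $E$ with the given determinant, $\Phi\in\Gamma(W^+\otimes E)$, and $(\cdot)_{00}$ is the projection to $\mathfrak{su}(W^+)\otimes\mathfrak{su}(E)$. The connection $A$ is *irreducible* if $E$ has no parallel subbundle other than $0$ and $E$. Let $M^{*,0}_{W,E}(g)$ be the space of solutions with $A$ irreducible and $\Phi\not\equiv0$, modulo unitary gauge transformations of constant determinant.

### 1.1. Previous results

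- **PU(2) monopoles.** Feehan and Leness [FL, Theorem 1.3] proved regularity after adding to (1) a generic endomorphism $\tau_0$ of $\Lambda^+$, a generic complex one-form $\vartheta_0$, and two infinite sequences of holonomy perturbations. Feehan [Fe, Theorem 1.3] and Teleman [Te, Theorem 3.19] removed the holonomy perturbations. They need a generic metric and Clifford map *together with* generic $\tau_0$ and $\vartheta_0$. This is still the version used in [FL2, §2.4]. Feehan [Fe, §1] names an analogue of the Freed–Uhlenbeck theorem as the result one would ideally like.
- **Higher rank monopoles.** Zentner [Ze] studies (1) for general $N$. I know of no generic metrics result for $N\geq3$.
- **Instantons.** The Freed–Uhlenbeck theorem [FU], [DK, §4.3] covers SU(2) and SO(3); see also the recent survey [GKMT, §IV.1]. In higher rank, Kronheimer [Kr] uses holonomy perturbations.
- **Seiberg–Witten monopoles.** Scala [Sc] showed that an earlier claimed proof of a generic metrics theorem was incorrect. He proved the theorem near Kähler metrics, under a degree condition, and left the general case open.

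### 1.2. New results

Put $\Theta=N\,F_{\det W^+}+2F_{\det E}$. This two-form depends only on the fixed connections.

**Theorem A.** *Suppose that $N$ is odd or that $\Theta\not\equiv0$. For a generic metric $g$, and every rank $N$ bundle $E$ with the given determinant, every solution of (1) with $A$ irreducible and $\Phi\not\equiv0$ is regular. Hence $M^{*,0}_{W,E}(g)$ is a smooth manifold of dimension*
$$-2p_1(\mathfrak{su}(E))-(N^2-1)(1-b_1+b^+)+2\operatorname{ind}_{\mathbb C}D_A-1 .$$

The hypothesis is automatic if $Nc_1(W^+)+2c_1(E)$ is not torsion. If it fails, adding any non-closed imaginary one-form to one of the fixed connections restores it. These connections need not be generic. Remark 5.3 explains the excluded case.

For $N=2$, Theorem A gives the conclusion of [FL, Theorem 1.3] with every perturbation equal to zero. The levels of the space of ideal monopoles in [FL, Theorem 1.1] are then products $M_{W,E_{-\ell}}\times\operatorname{Sym}^\ell X$, where $c_2(E_{-\ell})=c_2(E)-\ell$. All the spaces $M^{*,0}_{W,E_{-\ell}}$ are regular simultaneously.

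**Theorem B.** *Let $G$ be any compact Lie group and $P\to X$ a principal $G$-bundle. For a generic metric, every anti-self-dual connection on $P$ with holonomy algebra $\operatorname{Lie}G$ is regular.*

**Theorem C.** *Fix a closed imaginary two-form $\varpi$, possibly zero. Consider the Seiberg–Witten equations*
$$\rho((F_B-\varpi)^+)=(\Phi\otimes\Phi^*)_0,\qquad D_B\Phi=0$$
*for a connection $B$ on $\det W^+$ and $\Phi\in\Gamma(W^+)$. For a generic metric, every solution with $\Phi\not\equiv0$ is regular.*

**Theorem D.** *Let $\Sigma$ be a compact manifold, possibly with boundary. Take a generic smooth family of metrics parametrized by $\Sigma$, with prescribed values over $\partial\Sigma$. Then the parametrized moduli spaces of the solutions in Theorems A–C are regular over the interior of $\Sigma$.*

### 1.3. Method

As in [FU], a cokernel element that is orthogonal to all variations of the metric satisfies an extra pointwise equation $T=0$. In higher rank, pointwise linear algebra does not show that such an element vanishes. We show that it vanishes when the Taylor coefficients of $g$ at a suitable point are algebraically independent.

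For such a metric, every algebraic differential identity satisfied by the fields can be formally differentiated with respect to $g$, even if the solution does not deform. We differentiate in directions that oscillate along a complex null phase. The resulting waves fill out the whole representation, and the derivative of $T=0$ then forces the cokernel element to vanish.

The idea that failures of universal transversality are themselves non-generic appears in [Fe, Te]. It is developed for Petri's condition in [We, DW] and for Laplace eigenvalues in [GK, MS]. The module structure on Kähler differentials used in §3 is due to Johnson [Jo]. Lemma 3.4 is a form of Kalman's controllability criterion.

## 2. The local statement

We treat three problems together.

- **(M)** $\mathfrak g=\mathfrak{su}(N)$, $U=\mathbb C^N$, $\mathbb S=W\otimes E$, and $F=(F_A)_0$.
- **(SW)** $\mathfrak g=\mathfrak u(1)$, $U=\mathbb C$, $\mathbb S=W$, and $F=\frac12(F_B-\varpi)$.
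- **(I)** $\mathfrak g=\operatorname{Lie}G$, $U=0$, $\mathbb S=0$, and $F$ is the curvature.

Write $\mathfrak g_P$ for the adjoint bundle. All inner products are real, and are extended bilinearly when we extend scalars. We identify vectors and covectors, and use the Clifford relation $xy+yx=-2\langle x,y\rangle$. After scaling the invariant inner product on $\mathfrak g$, the equations read

$$F^+=\mu(\Phi),\qquad D\Phi=0,\qquad\text{where }\langle\mu(\Phi),v\rangle=\tfrac12\langle v\cdot\Phi,\Phi\rangle. \tag{2}$$

Their linearization is $L(a,\phi)=(d_A^+a-d\mu_\Phi(\phi),\ D\phi+a\cdot\Phi)$. Its cokernel consists of the smooth sections $(v,\psi)$ of $(\Lambda^+\otimes\mathfrak g_P)\oplus\mathbb S^-$ such that

$$d_A^*v+\nu(\Phi,\psi)=0,\qquad D\psi-v\cdot\Phi=0, \tag{3}$$

where $\langle\nu(\Phi,\psi),a\rangle=\langle a\cdot\Phi,\psi\rangle$.

Near each point $p$, fix coordinates $x^j$ centred at $p$ and trivializations of the bundles, independently of $g$. We do this so that every $g$ has an orthonormal coframe $e^a$ acting on $\mathbb S$ by the same constant matrices. The connection on $\mathbb S$ is then
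$$d+(\text{spin connection of the coframe})+A+\alpha .$$
Here $A$ is a $\mathfrak g$-valued one-form with curvature $F$, and $\alpha$ is an imaginary one-form that depends on neither $g$ nor the solution. In case (SW) we take $2d\alpha=\varpi$, and in case (I) we take $\alpha=0$. We write $F$ and $v$ in frame components.

### Varying the metric

Let $s$ be a trace-free symmetric endomorphism of $TX$. It acts on two-forms as a derivation, and this action identifies such endomorphisms with $\operatorname{Hom}(\Lambda^-,\Lambda^+)$. Under the variation $\dot e^a=s_{ab}e^b$, the pair $(F^+-\mu(\Phi),D\Phi)$ changes by

$$\Big(-sF^-,\ \ -s_{ab}\,e_a\cdot\nabla_b\Phi-\tfrac12(\nabla_bs_{ab})\,e_a\cdot\Phi\Big). \tag{4}$$

The second entry is the case $\dot g=h=2s$ of the Bourguignon–Gauduchon formula [BG],
$$\dot D=-\tfrac12h_{ab}\,e_a\cdot\nabla_b+\tfrac14(d\operatorname{tr}h-\operatorname{div}h)\cdot{}.$$
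Rotating the coframe amounts to applying an automorphism of $W$. At a solution, such a rotation contributes an element of the image of $L$.

Suppose that $(v,\psi)$ solves (3) and is $L^2$-orthogonal to all variations of the metric. Pairing with (4) and integrating by parts gives the pointwise equation

$$T(\sigma):=\langle v,\sigma F^-\rangle+\tfrac12\sigma_{ab}\big(\langle e_a\cdot\nabla_b\Phi,\psi\rangle-\langle e_a\cdot\Phi,\nabla_b\psi\rangle\big)=0 \tag{5}$$

for every trace-free symmetric $\sigma$.

### Transcendental points and generating points

Regard the fibre of $\mathbb S^\pm$ as a real vector space. Its complexification is

$$\mathbb S^\pm\otimes_{\mathbb R}\mathbb C\cong S^\pm\otimes V,\qquad V=U\oplus\overline U, \tag{6}$$

where $S^\pm\cong\mathbb C^2$ are the half-spin representations. Clifford multiplication and the spin connection act on $S^\pm$, while $A$ and $\alpha$ act on $V$. In cases (M) and (SW), $\mathfrak g\otimes\mathbb C$ acts faithfully on $V$.

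Let $k_p\subset\mathbb C$ be a countable field containing the Taylor coefficients of $\alpha$ at $p$. We also require it to contain the finitely many constants describing Clifford multiplication, $\mathfrak g$ and its action, the inner products, and (6).

Call $p$ **transcendental** for $g$ if the Taylor coefficients at $p$ of the ten functions $g_{ij}$, $i\le j$, are algebraically independent over $k_p$.

Call $p$ **generating** for a solution if the following holds.

- In cases (M) and (SW): the values at $p$ of all covariant derivatives of $\Phi$, of order $\geq0$, generate $\mathbb S_p$ as a real Clifford module.
- In case (I): the components at $p$ of all covariant derivatives of $F$, of order $\ge 0$, span $\mathfrak g$.

The generating points form an open set.

**Theorem 2.1.** *Let $(A,\Phi,v,\psi)$ be a smooth solution of (2), (3) and (5) near $p$. If $p$ is transcendental and generating, then $(v,\psi)$ vanishes to infinite order at $p$.*

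We prove this in §§3–4. Section 5 finds generating points, and §6 deduces the main theorems.

## 3. Formal variations

Let $K$ be the field of fractions of $\mathbb C[[x^1,\dots,x^4]]$. Let $k\subset K$ be the field of fractions of $k_p[[x^1,\dots,x^4]]$. Both are closed under the derivations $\partial_j$. Replace all the geometric data by their Taylor series at $p$, so that they become arrays of elements of $K$. For a real or complex vector space $Y$, write $Y_K$ for its extension of scalars.

**Lemma 3.1.** *The series $\partial^\beta g_{ij}$, for $i\le j$ and all multi-indices $\beta$, are algebraically independent over $k$.*

*Proof.* After clearing denominators, a relation has the form $\sum_\gamma x^\gamma P_\gamma(\partial^\beta g_{ij})=0$, where the $P_\gamma$ are polynomials over $k_p$, not all zero. Choose $\gamma$ with $P_\gamma\ne0$ and $|\gamma|$ least. The coefficient of $x^\gamma$ in the relation is $P_\gamma(\partial^\beta g_{ij}(0))$. This is non-zero because $p$ is transcendental. ∎

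A **null gradient** is a formal vector field $u=\operatorname{grad}\chi$, with $\chi\in\mathbb C[[x]]$, such that $\langle u,u\rangle=0$ and $u(0)\neq0$. It satisfies $\nabla_uu=0$.

Every non-zero complex null vector at $p$ is the value of a null gradient. Indeed, if its $x^1$-component is non-zero, the equation $\langle d\chi,d\chi\rangle=0$ can be solved for $\partial_1\chi$ near the corresponding covector. The formal Cauchy–Kovalevskaya theorem then applies.

Fix a null gradient $u=\operatorname{grad}\chi$. Let $\mathcal D=K[\partial_1,\dots,\partial_4]$ be the ring of differential operators over $K$. Introduce constant indeterminates $\eta_1,\dots,\eta_4,t,\lambda$, and define two left $\mathcal D$-modules:

$$\begin{aligned}
\mathcal M_0&=K(\eta)((t^{-1})), &&\partial_j\text{ acting as }\partial_j+t\eta_j,\\
\mathcal M&=\mathcal M_0((\lambda^{-1})), &&\partial_j\text{ acting as }(\text{its action on }\mathcal M_0)+\lambda\,\partial_j\chi .
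\end{aligned}$$

Elements of $\mathcal M$ can be thought of as amplitudes multiplying $e^{\lambda\chi+t\eta\cdot x}$. We regard $K\subset\mathcal M_0\subset\mathcal M$ as $K$-subspaces.

Write an $\mathcal M$-valued field as $z=\sum z_j\lambda^j$, with coefficients in $\mathcal M_0$. Write $z=O(\lambda^n)$ if $z_j=0$ for all $j>n$. Then
$$(\nabla z)_j=u\otimes z_{j-1}+\nabla z_j .$$

**Lemma 3.2.** *For any symmetric matrix $h_{ij}$ over $\mathcal M$ there is a derivation $\delta:K\to\mathcal M$ that vanishes on $k$, commutes with every $\partial_j$, and satisfies $\delta g_{ij}=h_{ij}$.*

*Proof.* Let $0\ne P\in\mathcal D$ have order $n$. On $\mathcal M_0$ it acts as $t^n$ times its principal symbol at $\eta$, plus lower powers of $t$. So it acts bijectively on $\mathcal M_0$. On $\mathcal M$ it acts as a polynomial $\sum\lambda^jP_j$, with $P_j\in\mathcal D$ and $P_0=P$. The highest non-zero $P_j$ is bijective on $\mathcal M_0$, so $P$ is bijective on $\mathcal M$.

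It follows that $\mathcal M$ is an injective $\mathcal D$-module. To check Baer's criterion, let $f:I\to\mathcal M$ be a homomorphism from a non-zero left ideal. Choose $0\neq P\in I$ and $m\in\mathcal M$ with $Pm=f(P)$. The ring $\mathcal D$ is a Noetherian domain, hence an Ore domain. So for any $P'\in I$ there are $R$ and $R'\ne0$ with $RP=R'P'$. Then $R'(f(P')-P'm)=0$, and therefore $f(P')=P'm$.

The space of Kähler differentials $\Omega_{K/k}$ is a $\mathcal D$-module under
$$\partial_j(f_1\,\mathrm df_2)=(\partial_jf_1)\,\mathrm df_2+f_1\,\mathrm d(\partial_jf_2).$$
This is well defined because $\partial_jk\subset k$ [Jo]. In characteristic zero, algebraically independent elements have linearly independent differentials. By Lemma 3.1, the ten elements $\mathrm dg_{ij}$ therefore generate a free $\mathcal D$-submodule. By injectivity, the assignment $\mathrm dg_{ij}\mapsto h_{ij}$ extends to a homomorphism $\Omega_{K/k}\to\mathcal M$. Compose it with $\mathrm d:K\to\Omega_{K/k}$. ∎

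**Lemma 3.3.** *(a) A matrix operator $\Box$ over $K$ with principal part $-g^{ij}\partial_i\partial_j\cdot\mathrm{Id}$ is bijective on $\mathcal M$-valued fields. It raises the order in $\lambda$ by exactly one.*

*(b) Let $\mathcal P$ be the operator $(a,\phi)\mapsto(d_A^*a,L(a,\phi))$, or the operator in (3). If $\mathcal Pz=O(\lambda^j)$, then $z=O(\lambda^j)$, and $z_j$ lies in the kernel of the principal symbol of $\mathcal P$ at $u$.*

*Proof.* (a) Since $u$ is null, $\Box$ acts as $\lambda(-2u^j\partial_j+C)+O(1)$, for some matrix $C$ over $K$. On $\mathcal M_0$-valued fields, the operator in brackets has leading term $-2t\,\eta_ju^j\neq0$. So it is bijective.

(b) The operators $dd^*+2d^*d^+$ on one-forms, $2d^+d^*$ on self-dual forms, and $D^2$ all have the principal part in (a). Hence there is a first-order operator $\mathcal Q$ such that (a) applies to $\mathcal{QP}$. Since $\mathcal{QP}z=O(\lambda^{j+1})$, we get $z=O(\lambda^j)$. The last assertion is the vanishing of the $\lambda^{j+1}$ coefficient of $\mathcal Pz$. ∎

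### Normalized variations

Let $s$ be a trace-free symmetric matrix over $K$. Choose $\delta$ as in Lemma 3.2 with $\delta g=2s_{ab}\,e^a\otimes e^b$, and apply it entrywise to all our data.

Consider any polynomial identity, with coefficients in $k$, among the data and their derivatives. Because $\delta$ is a derivation commuting with the $\partial_j$, *the linearization of that identity holds*. This applies in particular to (2), (3) and (5).

Every identity that we linearize is gauge covariant. Its linearization therefore remains true if we add to $\delta$ an infinitesimal gauge transformation with parameter in $(\mathfrak{spin}(4)\oplus\mathfrak g)\otimes\mathcal M$. We use this freedom to arrange that

$$\delta e^a=s_{ab}e^b,\qquad d_A^*a=0,\qquad\text{where } a:=\delta A. \tag{7}$$

The first condition removes the skew part of $\delta e$. The second is possible because $d_A^*d_A$ is bijective, by Lemma 3.3(a). We call the result a **variation along $u$**, with source $s$.

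Now let $Y$ be $V$ or $\mathfrak g$, with its connection. For $w\in Y_K\otimes_K\mathcal M_0$, let $[w]$ be the smallest $K$-subspace of $Y_K$ such that $w\in[w]\otimes_K\mathcal M_0$.

**Lemma 3.4.** *Suppose $(\nabla_u+\kappa)w=z$, with $\kappa\in K$ and $z\in Y_K$. Then $[w]$ contains $z$ and is $\nabla_u$-invariant.*

*Proof.* Comparing leading terms in $t$ shows that $w$ involves only negative powers of $t$. Let $\ell\in Y_K^*$ satisfy $\ell(w)=0$. Differentiating along $u$ gives
$$(\nabla_u\ell)(w)+\ell(z)=0.$$
The first term involves only negative powers of $t$, and the second lies in $K$. So both vanish. Thus the annihilator of $[w]$ is $\nabla_u$-invariant and kills $z$. ∎

**Lemma 3.5.** *Let $u'$ be a null gradient with $\langle u,u'\rangle\neq0$, and let $Y'\subset Y_K$ be a $\nabla_{u'}$-invariant subspace. Let $Z$ be a $Y$-valued spinor or form whose components lie in $Y'$. For any variation along $u$ with $a=O(\lambda)$, we have $\delta Z=O(1)$ modulo $Y'\otimes_K\mathcal M$.*

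*Proof.* Differentiation along $u'$ acts on $\mathcal M$ as $\lambda\langle u,u'\rangle+O(1)$. So it raises the order by exactly one.

Write $u'=\operatorname{grad}\chi'$. Linearizing $g^{ij}\partial_i\chi'\partial_j\chi'=0$ gives $u'(\delta\chi')=O(1)$. Hence $\delta\chi'=O(\lambda^{-1})$ and $\delta u'=O(1)$.

Choose a $K$-linear surjection $\Pi:Y_K\to K^n$ with kernel $Y'$. Since $Y'$ is invariant, $\nabla_{u'}\Pi=C\Pi$ for some matrix $C$ over $K$. Linearizing this, and using the bounds on $a$ and $\delta u'$, gives
$$\nabla_{u'}\delta\Pi=C\,\delta\Pi+(\delta C)\Pi+O(\lambda).$$
The restriction $R=\delta\Pi|_{Y'}$ therefore satisfies $(\nabla_{u'}-C)R=O(\lambda)$, so $R=O(1)$. Finally, linearizing $\Pi Z=0$ gives $\Pi\,\delta Z=-RZ=O(1)$. ∎

## 4. Proof of Theorem 2.1

### Linear algebra of a null vector

Identify the tangent space over $K$ with $S^+_K\otimes S^-_K$, and $\Lambda^\pm$ with $\operatorname{Sym}^2S^\pm$. Up to a non-zero constant, Clifford multiplication is contraction using the symplectic forms on $S^\pm$.

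Write $u=\pi_+\otimes\pi_-$. Choose null vectors $m_+\in\pi_+\otimes S^-_K$ and $m_-\in S^+_K\otimes\pi_-$ with $\langle m_+,m_-\rangle=1$. Put $\omega_\pm=u\wedge m_\pm$. This is a non-zero multiple of $\pi_\pm^2$, so $\omega_\pm\in\Lambda^\pm$. The following facts can be read off from this description.

- **(L1)** $u^\perp=\operatorname{span}(u,m_+,m_-)$. A one-form $a$ with $\langle u,a\rangle=0$ and $(u\wedge a)^+=0$ lies in $\operatorname{span}(u,m_-)$. A self-dual form $v$ with $\iota_uv=0$ is a multiple of $\omega_+$.
- **(L2)** Multiplication by $u$ on $S^\pm_K$ has kernel $K\pi_\pm$ and image $K\pi_\mp$. As $y$ ranges over all vectors, $u\cdot y$ ranges over all linear maps $S_K^+\to K\pi_+$.
- **(L3)** The product $u\cdot m_-$ vanishes on $S_K^+$. Also $m_-\cdot\pi_-=0$, and $m_-\cdot\pi_+$ is a non-zero multiple of $\pi_-$.
- **(L4)** $u\cdot\omega_+=0$. There is $c\ne0$ such that $u\cdot v\cdot\pi_+=c\,v(u,m_+)\,\pi_-$ for all $v\in\Lambda^+$.

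Since $u(0)$ can be any non-zero null vector, the null gradients span the tangent space over $K$. The corresponding forms $\omega_+$ span $\Lambda^+_K$.

### Step 1. The wave produced by a variation

*Cases (M) and (SW).* Put $Z=\Phi$ and $Y=V$. Take a variation along $u$ with source $s$, and write $\phi=\delta\Phi$ and $y=s(u)$. By (4) and (7),
$$d_A^*a=0,\qquad d_A^+a-d\mu_\Phi(\phi)=sF^-,\qquad D\phi+a\cdot\Phi=\tfrac12\lambda\,y\cdot\Phi+O(1).$$
Lemma 3.3 gives $(a,\phi)=O(\lambda)$. By (L1) and (L2), the one-form part of $a_1$ lies in $\operatorname{span}(u,m_-)$, and
$$\delta\Phi=\lambda\,\pi_+\otimes w+O(1)\qquad\text{for some } w\in V_K\otimes_K\mathcal M_0 . \tag{8}$$

The coefficient of $\lambda$ in the linearized Dirac equation is
$$u\cdot\phi_0+D\phi_1+a_1\cdot\Phi=\tfrac12\,y\cdot\Phi .$$
Multiply by $u$. The first term disappears because $u$ is null, and the third disappears by (L3). Since $\nabla u$ is symmetric,
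$$0=D(u\cdot\phi_1)=-u\cdot D\phi_1-(2\nabla_u+\operatorname{div}u)\phi_1 .$$
Hence
$$(2\nabla_u+\operatorname{div}u)\phi_1=-\tfrac12\,u\cdot y\cdot\Phi .$$
The line $K\pi_+$ is $\nabla_u$-invariant, because $\nabla_uu=0$. So there is $\kappa\in K$ with
$$(\nabla_u+\kappa)w=z, \tag{9}$$
where $z\in V_K$ is defined by $\pi_+\otimes z=-\frac14u\cdot y\cdot\Phi$.

Every vector $y$ equals $s(u)$ for some symmetric $s$. We can make $s$ trace-free by adding a multiple of $m_+\otimes m_-+m_-\otimes m_+$. By (L2), every component of $\Phi$ therefore occurs as $z$ for some source.

*Case (I).* Put $Z=F$ and $Y=\mathfrak g$. Now $d_A^*a=0$ and $d_A^+a=sF=O(1)$. By Lemma 3.3 and (L1), we have $a=O(1)$ and $a_0=u\otimes w'+m_-\otimes w$. Therefore
$$\delta F=d_Aa-sF=\lambda\,\omega_-\otimes w+O(1). \tag{8$'$}$$

Evaluate the $\lambda^0$ coefficient of $d_A^+a=sF$ on $(u,m_+)$. The term $u\wedge a_{-1}$ contributes nothing, and $\omega_+$ is self-dual. So
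$$(sF)(u,m_+)=(d_Aa_0)(u,m_+)=\nabla_uw-a_0([u,m_+]).$$
Here we used $a_0(u)=0$ and $a_0(m_+)=w$.

Both $u$ and $m_+$ annihilate $\chi$, so $[u,m_+]\in u^\perp$. By (L1), $a_0([u,m_+])$ is a $K$-multiple of $w$. Thus (9) holds again, with $z=(sF)(u,m_+)$. Since $s$ is an arbitrary map $\Lambda^-\to\Lambda^+$, every component of $F$ occurs as $z$.

### Step 2. The waves span everything

Let $Y_u\subset Y_K$ be the sum of the spaces $[w]$ over all variations along $u$. We claim that

$$Y_u=Y_K\quad\text{for every null gradient }u. \tag{10}$$

By (9) and Lemma 3.4, $Y_u$ is $\nabla_u$-invariant and contains all components of $Z$.

Let $u'$ be a null gradient with $\langle u,u'\rangle\ne0$. Apply Lemma 3.5 with $Y'=Y_{u'}$. By (8) or (8′), every variation along $u$ has $[w]\subset Y_{u'}$. Hence $Y_u\subset Y_{u'}$, and by symmetry $Y_u=Y_{u'}$.

The complex null cone is irreducible and is not contained in a hyperplane. So for any two null gradients there is a third that is orthogonal to neither. It follows that $Y_u$ is independent of $u$.

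This common subspace is invariant under every $\nabla_u$, and hence under all covariant derivatives. So it contains the components of all covariant derivatives of $Z$. Power series whose values at $p$ are linearly independent are linearly independent over $K$. Since $p$ is generating, (10) follows.

### Step 3. The cokernel element vanishes

Linearize (3). The terms that do not involve $(\delta v,\delta\psi)$ are linear in $a$, $\phi$, $s$ and $\nabla s$, so they are $O(\lambda)$. By Lemma 3.3, (L1) and (L2),

$$\delta v=\lambda\,\omega_+\otimes\zeta+O(1),\qquad \delta\psi=\lambda\,\pi_-\otimes\zeta'+O(1) \tag{11}$$

for some $\zeta\in\mathfrak g_K\otimes_K\mathcal M_0$ and $\zeta'\in V_K\otimes_K\mathcal M_0$.

*Case (I).* Equation (5) says that the tensor $\langle v\otimes F\rangle_{\mathfrak g}\in\Lambda^+\otimes\Lambda^-$ vanishes. The coefficient of $\lambda$ in its linearization is
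$$\omega_+\otimes\langle\zeta,F\rangle_{\mathfrak g}+\langle v,w\rangle_{\mathfrak g}\otimes\omega_-=0 .$$
Evaluate the first factor on $(u,m_+)$. Since $\omega_+(u,m_+)=0$, we get $\langle v(u,m_+),w\rangle=0$. This holds for every variation along $u$, so (10) gives $v(u,m_+)=0$. As the forms $\omega_+$ span $\Lambda_K^+$, we conclude that $v=0$.

*Cases (M) and (SW).* Choose a vector $n$ with $\langle n,u\rangle=1$ and $\langle n,m_-\rangle=0$. Put $\sigma=n\otimes m_-+m_-\otimes n$. Then $\sigma$ is trace-free, with $\sigma(u)=m_-$ and $\sigma(m_-)=0$. In particular $\sigma\omega_-=0$.

Linearize the tensor equation $T=0$, and then contract with $\sigma$. All of $a,\phi,\delta v,\delta\psi,s,\nabla s$ are $O(\lambda)$. So only $d_Aa$, $\nabla\phi$ and $\nabla\delta\psi$ contribute to the coefficient of $\lambda^2$, which is
$$\langle v,\sigma(u\wedge a_1)^-\rangle+\tfrac12\langle m_-\cdot(\pi_+\otimes w),\psi\rangle-\tfrac12\langle m_-\cdot\Phi,\pi_-\otimes\zeta'\rangle=0 .$$

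The first term vanishes because the two-form part of $u\wedge a_1$ is a multiple of $\omega_-$. The third vanishes because multiplication by $m_-$ is skew and kills $\pi_-$. By (L3), we are left with $\langle\pi_-\otimes w,\psi\rangle=0$.

By (10), $\psi$ is orthogonal to $\pi_-\otimes V_K=u\cdot(S^+\otimes V)_K$. Thus $u\cdot\psi=0$ for every null gradient $u$, and so $\psi=0$.

Equation (3) now gives $v\cdot\Phi=0$. The coefficient of $\lambda$ in the linearization of this identity is
$$(\omega_+\otimes\zeta)\cdot\Phi+v\cdot(\pi_+\otimes w)=0 .$$
Multiplying by $u$ and using (L4) gives $v(u,m_+)\,w=0$. By (10), $v(u,m_+)\in\mathfrak g_K$ acts trivially on $V_K$. The action is faithful, so $v(u,m_+)=0$. As before, $v=0$.

In all cases the Taylor series of $(v,\psi)$ vanishes. This proves Theorem 2.1. ∎

## 5. Existence of generating points

Fix any metric and a smooth solution. Call a parallel subbundle over an open set *admissible* if it is of the following kind.

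- In case (M): a complex subbundle $E'\subset E$ such that $\Phi$ is a section of $W^+\otimes E'$.
- In case (I): a bundle of Lie subalgebras $\mathfrak h\subset\mathfrak g_P$ such that $F$ is $\mathfrak h$-valued.

The next lemma uses the logarithmic convexity method of Agmon and Nirenberg [AN] in radial gauge, following [DK, Lemma 4.3.21] and [FL, §5.3].

**Lemma 5.1.** *If there is an admissible subbundle of rank $n$ over some non-empty open set, then there is one of rank at most $n$ over $X$.*

*Proof.* Fix $R>0$ smaller than the injectivity radius. We first show that an admissible subbundle over a small ball about $x$ extends over $B(x,R)$.

Use radial gauge on $B(x,R)$. Over the small ball the subbundle is constant. In case (I) it is a subalgebra $\mathfrak h\subset\mathfrak g$, and $A$ is $\mathfrak h$-valued there because $\partial_rA=\iota_{\partial_r}F$. In case (M) it is a subspace $U'\subset\mathbb C^N$, and $A$ takes values there in the subalgebra $\mathfrak h\subset\mathfrak{su}(N)$ preserving $U'$. Note that $\mu(W^+\otimes U')\subset\Lambda^+\otimes\mathfrak h$.

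On $B(x,R)$, let $b$ be the $\mathfrak h^\perp$-component of $A$, and let $\varphi$ be the $U'^\perp$-component of $\Phi$. In case (I) take $\varphi=0$. Put $z=(b,\varphi)$. Projecting (2) gives $|d^+b|+|D\varphi|\le C|z|$. In polar coordinates, with $g=dr^2+g_r$, this becomes
$$z'=P_rz+O(|z|),\qquad P_r=(-*_rd)\oplus D_r .$$
Here $D_r$ is a smooth family of first-order elliptic operators on $S^3$, and $P_r$ is symmetric on $L^2(S^3,g_r)$. All constants below are uniform for $r$ bounded away from $0$.

Put $H=\|z\|^2$ and $Q=\langle P_rz,z\rangle$. The contribution of $b$ to $Q$ is $-\int\langle db\wedge b\rangle$, which does not involve $g_r$. For $\varphi$ we use the elliptic estimate for $D_r$. We obtain
$$H'=2Q+O(H),\qquad Q'=2\|P_rz\|^2+O\big(\|P_rz\|\,\|z\|+H\big).$$

Where $H>0$, put $f=Q/H$ and $q=\|P_rz-fz\|/\|z\|$. Then $\|P_rz\|^2/H=q^2+f^2$, and so
$$f'\ge2q^2-C(q+|f|+1)\ge-C'(1+|f|).$$

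Suppose that $z\not\equiv0$. Since $z=0$ for small $r$, there are $0<r_1<r_2$ with $H(r_1)=0$ and $H>0$ on $(r_1,r_2]$. The last inequality bounds $f$ from above on $(r_1,r_2]$. Hence $(\log H)'=2f+O(1)$ is bounded above there. This contradicts $H(r_1)=0$. So $z\equiv0$, and the subbundle extends over $B(x,R)$.

Now take $n$ minimal over all non-empty open sets. By the extension property and the connectedness of $X$, every point has a neighbourhood carrying an admissible subbundle of rank $n$. Over a connected open set, the intersection of two admissible subbundles is admissible. By minimality, the local subbundles agree on overlaps, so they glue. ∎

**Proposition 5.2.** *For any metric, each solution considered in Theorems A, B and C has a generating point.*

*Proof.* **(SW)** The real Clifford algebra is $M_2(\mathbb H)$, whose irreducible module has real dimension $8$. So $W_p$ is irreducible, and any point with $\Phi(p)\ne0$ is generating.

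**(I)** Let $\mathfrak h_x$ be the span of the components at $x$ of all covariant derivatives of $F$. On the open set where its dimension is maximal, $\mathfrak h$ is a smooth parallel subbundle.

Curvature preserves parallel subbundles, so $[F,\mathfrak h]\subset\mathfrak h$. Differentiating repeatedly gives $[\mathfrak h,\mathfrak h]\subset\mathfrak h$. Thus $\mathfrak h$ is admissible. By the Ambrose–Singer theorem and the holonomy hypothesis, the only admissible subbundle over $X$ is $\mathfrak g_P$. Lemma 5.1 now gives $\mathfrak h=\mathfrak g_P$ on this open set.

**(M)** Since $A$ is irreducible and $\Phi\not\equiv0$, the only admissible subbundle over $X$ is $E$. By Lemma 5.1, the same is true over every non-empty open set.

We claim that $A$ is irreducible over every connected open set. Suppose instead that $E=E'\oplus E''$ is a non-trivial parallel orthogonal splitting there. The curvature is block diagonal. So (1) gives $(\varphi'\otimes\varphi''^*)_0=0$, where $\varphi',\varphi''\in W^+$ are the components of $\Phi$ along any vectors of $E'$ and $E''$ respectively.

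An endomorphism of $\mathbb C^2$ that is scalar and has rank at most one is zero. Hence at each point $\Phi$ lies in $W^+\otimes E'$ or in $W^+\otimes E''$. One of $E'$, $E''$ is then admissible over a smaller open set. This contradiction proves the claim.

Let $O_0=\{\Theta\neq0\}$ if this set is non-empty, and let $O_0=X$ otherwise. Let $\mathbb S'_x$ be the real Clifford submodule generated by the covariant derivatives of $\Phi$ at $x$. Choose a connected open set $O\subset O_0$ on which $\dim\mathbb S'_x$ takes its maximum over $O_0$. Then $\mathbb S'$ is a non-zero smooth parallel subbundle over $O$.

The bundles $\mathbb S'+i\mathbb S'$ and $\mathbb S'\cap i\mathbb S'$ are parallel complex Clifford submodules. Each therefore has the form $W\otimes E'$ with $E'$ parallel. By the claim, either $\mathbb S'=\mathbb S$ or $\mathbb S=\mathbb S'\oplus i\mathbb S'$.

In the second case $\mathbb S'$ is a Clifford module of real rank $4N$, so $N$ is even. Moreover the curvature of $\mathbb S$ is skew-Hermitian and preserves a real form. Its complex trace $2\Theta$ is then both imaginary and real, so $\Theta=0$ on $O$. This contradicts the hypothesis of Theorem A and the choice of $O_0$. Hence $\mathbb S'=\mathbb S$ on $O$. ∎

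**Remark 5.3.** Suppose that $N$ is even and $\Theta\equiv0$. The proofs still give regularity at every irreducible solution with $\Phi\not\equiv0$, except possibly those for which $\Phi$ locally lies in a parallel Clifford-invariant real form of $\mathbb S$.

Such solutions reflect an extra symmetry. Take $N=2$ and $X$ spin, with trivial determinant connections. Then $\mathbb S$ has a real structure preserved by every $A$. Suppose that $(A,\Phi)$ is a solution with $\Phi\not\equiv0$ real, and that $\operatorname{ind}_{\mathbb C}D_A\le0$. Then there is a non-zero imaginary $\psi\in\Gamma(\mathbb S^-)$ with $D\psi=0$, and $(0,\psi)$ solves (3). So such a solution is never regular, whatever the metric. We do not determine for which metrics these solutions exist.

## 6. Proof of the main theorems

Theorems A–C are the case of Theorem D in which $\Sigma$ is a point. Let $d=\dim\Sigma$. Let $\mathcal F$ be the space of smooth families of metrics $\gamma=(g_b)_{b\in\Sigma}$ with the prescribed boundary values. It is an open subset of a separable affine Fréchet space.

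Call a solution *good* if the image of $L$, together with the variations of the equations induced by all variations of the metric, is the whole target space.

**Step 1. For generic $\gamma$, all the solutions in question over $\operatorname{int}\Sigma$ are good.**

Fix a countable dense set $\{p_i\}\subset X$. Choose $d+1$ distinct points $p_{i_0},\dots,p_{i_d}$ and a compact set $\Sigma'\subset\operatorname{int}\Sigma$. For each $j$, choose a non-zero polynomial over $k_{p_{i_j}}$ in the Taylor coefficients of the metric at $p_{i_j}$.

The common zero set of these polynomials is a real algebraic set of codimension at least $d+1$ in a finite-dimensional product of jet spaces. The families whose jets avoid it over $\Sigma'$ form an open subset of $\mathcal F$. This subset is dense. Indeed, almost every translate of a $d$-dimensional smooth family of jets avoids the zero set, and small translations can be realized using cutoff functions.

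Intersect over the countably many choices of points and polynomials, and over an exhaustion of $\operatorname{int}\Sigma$. For generic $\gamma$ and every $b\in\operatorname{int}\Sigma$, all but at most $d$ of the points $p_i$ are then transcendental for $g_b$.

Take a solution for such a $g_b$, of the kind considered in Theorems A–C. By elliptic regularity we may assume that it is smooth. Its generating points form a non-empty open set, by Proposition 5.2. So one of them is transcendental.

If the solution were not good, there would be a non-zero $(v,\psi)$ satisfying (3) and (5). By Theorem 2.1, it vanishes to infinite order at a point. As in Lemma 3.3(b), it solves a second-order linear system with principal part $-g^{ij}\partial_i\partial_j\cdot\mathrm{Id}$. Aronszajn's theorem [Ar] says that a solution of such a system on a connected manifold is zero if it vanishes to infinite order at a point. This is a contradiction.

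**Step 2. For generic $\gamma$, every good solution over $\operatorname{int}\Sigma$ is a regular point of the parametrized moduli space.**

Use $L^2_3$ configurations, and identify $\Lambda^+_g$ with $\Lambda^+_{g_0}$ by the isometry of §1. Let $c_0=(A_0,\Phi_0)$ be a smooth good solution for $(\gamma_0,b_0)$. Let $\mathcal S$ be the Coulomb slice $\{d_{A_0}^*(A-A_0)=0\}$.

Every configuration near $c_0$ is gauge equivalent to a nearby point of $\mathcal S$. On $\mathcal S$ the equations are Fredholm and their solutions are smooth. By gauge invariance, their derivative along $\mathcal S$ at $c_0$ has the same image as $L$.

Since $c_0$ is good, there is a finite-dimensional space $\mathcal H$ of variations of $\gamma_0$ such that the derivative along $\mathcal H\oplus T\mathcal S$ is surjective. It remains surjective on an open neighbourhood $\mathcal N$ of $(\gamma_0,b_0,c_0)$ in $\mathcal F\times\operatorname{int}\Sigma\times\mathcal S$.

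Let $\mathcal B_{\mathcal N}$ be the set of $\gamma$ for which there is a solution $(\gamma,b,c)\in\mathcal N$ where the derivative along $T\Sigma\oplus T\mathcal S$ is not surjective. We show that $\mathcal B_{\mathcal N}$ is meagre.

For any $\gamma$, the solutions $(\gamma+h,b,c)\in\mathcal N$ with $h\in\mathcal H$ form a smooth finite-dimensional manifold. Apply Sard's theorem to its projection to $\mathcal H$. This gives $\gamma+h\notin\mathcal B_{\mathcal N}$ for almost every small $h$. So $\mathcal B_{\mathcal N}$ has empty interior.

Next write $\mathcal N$ as a countable union of closed subsets of $\mathcal F\times\Sigma\times\mathcal S$. On each of them, impose the bounds $\|c-c_0\|_{L^2_4}\le n$ for $n=1,2,\dots$. Failure of surjectivity is a closed condition. By Rellich's lemma, this writes $\mathcal B_{\mathcal N}$ as a countable union of closed sets. Hence it is meagre.

By second countability, countably many sets $\mathcal N$ contain all good triples $(\gamma,b,c)$ up to gauge equivalence. Discarding the corresponding sets $\mathcal B_{\mathcal N}$ completes Step 2.

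Steps 1 and 2 prove the regularity statements for one bundle. There are only countably many bundles $E$ in Theorem A, so a single residual set works for all of them. The gauge group acts freely on irreducible pairs with $\Phi\not\equiv0$. The manifold structure and its dimension then follow from the usual slice theorem and index calculation; see [FL, §2] and [Ze, §1]. The final $-1$ in the dimension formula comes from the circle of constant scalar gauge transformations. ∎

In the following situation, the holonomy hypothesis of Theorem B is the same as irreducibility.

**Corollary 6.1.** *Let $X$ be simply connected, let $N$ be prime, and let $P$ be a $\mathrm{PU}(N)$-bundle that does not lift to $\mathrm{SU}(N)$. For a generic metric, every anti-self-dual connection on $P$ with finite stabilizer is regular.*

*Proof.* The holonomy group is connected, and its Lie algebra $\mathfrak h\subset\mathfrak{su}(N)$ has trivial centralizer. So $\mathfrak h$ is semisimple and acts irreducibly on $\mathbb C^N$. Since $N$ is prime, $\mathfrak h$ is simple.

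The corresponding connected subgroup of $\mathrm{SU}(N)$ contains the centre $\mathbb Z/N$, since otherwise $P$ would lift. If $N=2$, then $\mathfrak h=\mathfrak{su}(2)$. If $N$ is odd, the list of centres of simple groups leaves only $\mathfrak{su}(m)$ with $N\mid m$, or $\mathfrak e_6$ with $N=3$. Since $\operatorname{rank}\mathfrak h\le N-1$, we get $\mathfrak h=\mathfrak{su}(N)$. Now apply Theorem B. ∎
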